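\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}

\title{Existence of the infinite-dimensional limit of the Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free energy per site of the Hubbard model on $\Z^d$, with hopping amplitude $d^{-1/2}$, converges as $d$ goes to infinity. This holds at every temperature and for every on-site interaction, and the limit is the same for all anisotropic hoppings in which no axis dominates. The proof has two steps. The first is a subordination relation, which expresses the Green function through a random field of baths. The second is a deconvolution, which recovers this field from rare classical defects added to the lattice. The hopping along a small family of axes can then be replaced by a classical interaction between the defects, and the free energy becomes almost monotone in the dimension.
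\end{abstract}
\maketitle

\section{Introduction}

Lattice models become simpler when each site has many neighbours. For classical spins with couplings of order $1/d$, the free energy in dimension $d$ converges to that of mean-field theory \cite{PT}. In \cite{MV}, Metzner and Vollhardt found the corresponding scaling for electrons: the hopping must be of order $d^{-1/2}$, and the interaction then remains non-trivial. Their work, together with \cite{MH,GK}, led to dynamical mean-field theory, which is now a standard description of correlated materials \cite{GKKR}.

This theory presupposes that the Hubbard model has a limit as $d\to\infty$. To our knowledge, the convergence of the free energy had not been proved for a general coupling, filling and temperature. We prove it here. Before describing the method, we explain why the usual arguments do not apply.

The first obstacle is that product states are of no use. They give the ground energy of quantum spins on graphs of large degree \cite{BH}, and that of the Bose--Hubbard model with large coordination number \cite{FPP}. Fermionic versions of such results appear in \cite{KZE,NSZ}, but their error is as large as the whole kinetic energy in the scaling of \cite{MV}. This cannot be improved, because an even product state has no kinetic energy.

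The second obstacle is that the mean-field equations are not expected to determine the limit. The equations themselves have been studied, for instance in \cite{CKP} with an approximate impurity solver, and in \cite{GLY} in relation with the ghost Gutzwiller method. At low temperature, however, numerical work finds coexisting solutions \cite{GKKR} and incommensurate order \cite{FJ}. Showing that every limit point solves the equations would therefore still allow different dimensions to choose different solutions. Moreover, the repulsive model has a sign problem away from half filling, so no positive path integral is available to compare these solutions.

We compare two dimensions directly, as Guerra and Toninelli \cite{GT} compared two sizes of a spin glass. Suppose that a few axes carry a small part of the hopping. Second order perturbation theory suggests replacing them by an interaction which is linear in the squared amplitudes. If so, the free energy is almost a concave symmetric function of these squares, and spreading the hopping over more axes can hardly decrease it. The difficulty is to justify this at low temperature and uniformly in $d$, since an effective quantum interaction perturbs the dynamics from which it is computed. We avoid this by making the effective interaction classical. Each site is allowed, with a small weight, to turn into one of finitely many free systems, which we call probes. The frequencies of the probes reveal the local environment, and an interaction between their labels leaves the dynamics of the fermions unchanged.

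Our subordination relation is a rigorous form of the cavity construction of \cite{GKKR}, with site-dependent baths as in \cite{DK}. Its proof uses commutator bounds of Lieb--Robinson type \cite{LR,BP} and Mori's inner product \cite{Mo}. We also use Gaudin's observation \cite{Ga} that thermal correlations of odd operators are determined by anticommutators. The method gives neither a rate of convergence nor a closed formula for the limit.

Section \ref{S2} defines the model and states the results. Section \ref{S3} collects what we need about one site coupled to a bath. The subordination relation on the lattice is proved in Section \ref{S4}, and the main theorems in Section \ref{S5}. The commutator bounds and the deconvolution result are proved in Appendices \ref{AppA} and \ref{AppB}, and Appendix \ref{AppC} lists the parameters in the order in which they are chosen.

\section{The model and the main results}\label{S2}

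\subsection{Notations}
Majorana operators are self-adjoint operators $\xi_a$ with $\{\xi_a,\xi_b\}=2\delta_{ab}$. The algebra they generate is graded by parity, and $\tau$ is its normalized trace. For homogeneous $A,B$, the graded commutator $[A,B\}$ is the anticommutator if both are odd, and the commutator otherwise. For two columns $\xi,\xi'$ of odd operators, $\xi\bullet\xi'$ is the matrix with entries $\frac12\{\xi_a,\xi'_b\}$. For matrix-valued functions, we set
$$(f*g)(s)=\int_0^sf(s-s')g(s')\,ds'.$$

A \emph{weight} is a vector $t\in[0,\infty)^d$, of any length $d$, with Euclidean norm $|t|\le1$. Its largest entry is $|t|_\infty$. Let $\Lambda=(\Z/L\Z)^d$, with $L\ge4$ even. On $\Lambda$ or on $\Z^d$, we write $|x-y|$ for the graph distance, and we set $p_{xy}=t_j$ if $x$ and $y$ are neighbours along the axis $j$, and $p_{xy}=0$ otherwise. We also set
$$t_{xy}=\prod_jt_j^{|x_j-y_j|}.$$
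For a nearest-neighbour walk $w$, we denote by $t_w$ the product of the weights of its steps. The \emph{share} of a set $J$ of axes is $\sum_{j\in J}t_j^2$.

\subsection{Lattice fermions and reduction of the problem}
Each site carries a column $\gamma_x$ of $m$ Majorana operators, with $m$ even. Fix a real antisymmetric $m\times m$ matrix $k$, and an even self-adjoint polynomial $h$ in $m$ Majorana operators, whose copy at $x$ is $h_x$. With $K_{xy}=p_{xy}k$, the Hamiltonian is
\begin{equation}\label{H}
H=\frac i4\sum_{x\in\Lambda}\gamma_x^Tb_x+\sum_{x\in\Lambda}h_x,\qquad b_x=\sum_yK_{xy}\gamma_y.
\end{equation}
We write $K^J$, $b^J_x$ and $V^J=\frac i4\sum_x\gamma_x^Tb^J_x$ for the parts which come from the axes in $J$.

For example, take $m=4$, $c_{x\uparrow}=(\gamma_{x,1}+i\gamma_{x,2})/2$ and $c_{x\downarrow}=(\gamma_{x,3}+i\gamma_{x,4})/2$. If $k$ is the direct sum of two copies of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $t_j=d^{-1/2}$, a suitable $h$ gives the Hubbard model
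\begin{equation}\label{Hubbard}
H=-\frac1{\sqrt d}\sum_{|x-y|=1}\big(c^*_{x\uparrow}c_{y\uparrow}+c^*_{x\downarrow}c_{y\downarrow}\big)+\sum_x\big(Un_{x\uparrow}n_{x\downarrow}-\mu n_{x\uparrow}-\mu n_{x\downarrow}\big).
\end{equation}

For $0<\beta<\infty$, set
$$F(H)=-\frac1{\beta|\Lambda|}\log\tau(e^{-\beta H}),\qquad f(t)=\lim_{L\to\infty}F(H).$$
This is the usual thermodynamic limit in fixed dimension. For $\beta=\infty$, $f(t)$ is the ground energy per site.

\begin{problem}\label{problem}
Does $f(d^{-1/2},\ldots,d^{-1/2})$ converge as $d\to\infty$?
\end{problem}

The functional $F$ is concave, and $|F(H)-F(H')|\le\|H-H'\|/|\Lambda|$. The norm of a real linear combination of Majorana operators is the Euclidean norm of its coefficients. Hence,
\begin{equation}\label{Lip}
|f(t)-f(t')|\le C|t-t'|,
\end{equation}
and $f(t)$ is Lipschitz in $(k,h)$, uniformly in $t$. It is also Lipschitz in $1/\beta$, because the entropy per site is at most $\frac m2\log2$. Finally, $f(t)$ does not change when the entries of $t$ are permuted or when zeros are added to them.

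\subsection{Convergence of the free energy}
Our main result solves Problem \ref{problem}.

\begin{theorem}\label{main}
For all $k$, $h$ and $\beta\in(0,\infty]$, there is a number $f_\infty$ such that
$$\lim_{\eta\to0}\ \sup\big\{|f(t)-f_\infty|:\ |t|=1,\ |t|_\infty\le\eta\big\}=0.$$
The convergence is uniform when $k$, $h$ and $1/\beta$ remain bounded. In particular, the free energy of \eqref{Hubbard} converges as $d\to\infty$, for all $U$, $\mu$ and $\beta$.
\end{theorem}

By the Lipschitz bounds above, it suffices to prove the convergence for fixed $k$, $h$ and $\beta<\infty$. We fix them from now on.

The expectation of a term of the Hamiltonian is a supergradient of the free energy. Supergradients of converging concave functions converge wherever the limit is differentiable. Theorem \ref{main} has therefore the following consequence.

\begin{corollary}
For each $d$, choose any infinite volume limit of the Gibbs states of \eqref{Hubbard}. For fixed $\beta$ and $U$, the particle density converges as $d\to\infty$ for all but countably many $\mu$. For fixed $\beta$ and $\mu$, the double occupancy converges for all but countably many $U$.
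\end{corollary}

\subsection{Probes and the effective interaction}\label{probes}
\begin{definition}
A \emph{probe} is a one-site Hamiltonian
$$h'=\frac i2\gamma^Tv\xi+\frac i4\xi^TQ\xi,$$
where $\xi$ is a finite column of additional Majorana operators, $v$ is a real matrix with $\|v\|\le1$, and $Q$ is real and antisymmetric. A \emph{decoration} consists of probes $h^1,\ldots,h^q$ and a number $\varrho>0$.
\end{definition}

Given a decoration, each site receives enough additional Majorana operators for all the probes. It also receives an even register $\mathbb C^{q+1}$, with diagonal projections $\pi_0,\ldots,\pi_q$. We denote by $\mathfrak a$ the resulting one-site algebra. The value $\sigma_x\in\{0,\ldots,q\}$ of the register at $x$ is the \emph{label} of $x$. The decorated Hamiltonian $\mathbf H$ is \eqref{H} with $h$ replaced by
$$\mathbf h=\pi_0h+\sum_{i=1}^q\pi_i\big(h^i-\beta^{-1}\log\varrho\big).$$
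We use the unnormalized trace on the registers, and we write $\mathbf f(t)$ for the decorated free energy. Summing over the labels gives
\begin{equation}\label{decor}
0\le f(t)-\mathbf f(t)\le\frac\varrho\beta\sum_{i=1}^qe^{\beta\|h^i-h\|}.
\end{equation}
The labels commute with $\mathbf H$ and with all the Majorana operators.

The \emph{shape} of a closed walk $w=(x_0,x_1,\ldots,x_\ell=x_0)$ is the partition of $\{1,\ldots,\ell\}$ which records the coincidences between the $x_i$. Suppose that we are given an integer $r$ and, for each shape of length at most $r$, a real function $\Psi$ of the labels of the visited sites. We write $\Psi_w$ for this function evaluated along $w$. For a set $J$ of axes and $j\in J$, define
\begin{equation}\label{X}
X_j=\sum_wt'_w\Psi_w,\qquad X^J=\sum_{j\in J}t_j^2X_j.
\end{equation}
The first sum runs over the closed walks in $\Lambda$ of length at most $r$ which have exactly two steps in $J$, both along $j$, one of them being the first step. The factor $t'_w$ is the product of the weights of the other steps. Thus $X_j$ is a function of the labels which \emph{does not depend on the weights of the axes in $J$}.

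\begin{condition}\label{cond}
The set $J$ has share $u$, and its complement has share at least $1/2$. The state $\omega$ is the Gibbs state of $\mathbf H+W$, where $W$ is a real, translation invariant function of the labels. Changing one label changes $W$ by at most $\kappa\le1$.
\end{condition}

\begin{theorem}\label{kubo}
For every $\epsilon>0$, there exist a decoration for which the right-hand side of \eqref{decor} is at most $\epsilon$, an integer $r$, functions $\Psi$ and a constant $C_\epsilon$ such that, under Condition \ref{cond},
$$\frac1{|\Lambda|}\big|\omega(V^J-X^J)\big|\le u\big(\epsilon+C_\epsilon(u+\kappa)\big)+o(1).$$
The term $o(1)$ goes to zero with $|t|_\infty+1/L$, uniformly in $t$, $J$ and $W$.
\end{theorem}

\section{Impurity model and subordination}\label{S3}

\subsection{Baths and KMS states}
Let $\mathbf H^x$ be the cavity Hamiltonian, obtained from $\mathbf H$ by deleting all terms which involve the site $x$. There is a constant $C_0$, independent of $t$, of $L$ \emph{and of the decoration}, such that
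\begin{equation}\label{C0}
\|b_{x,a}\|\le C_0,\qquad\|[\mathbf H^x,b_{x,a}]\|\le C_0.
\end{equation}
Indeed,
$$i[\mathbf H^x,b_x]=\sum_yK_{xy}\,i[\mathbf h_y,\gamma_y]+\sum_{z\ne x}(K^2)_{xz}\gamma_z.$$
In each sum, the terms are self-adjoint and anticommute, so the squared norm of the sum is at most the sum of the squared norms. It remains to note that $\|[\mathbf h,\gamma_a]\|\le\max(2\|h\|,1)$, and that $(p^2)_{xx}$ and $(p^4)_{xx}$ are bounded by Lemma \ref{kernel}.

A \emph{bath} is a function $\Delta:\R\to M_m(\R)$ of the form
$$\Delta(s)_{ac}=\langle e^{sD}b_a,b_c\rangle,\qquad\|b_a\|\le C_0,\quad\|e^{sD}b_a-b_a\|\le C_0|s|,$$
where $e^{sD}$ is an orthogonal group on a real Hilbert space $\mathcal B$ spanned by the vectors $e^{sD}b_a$. The set $\D$ of baths is compact for locally uniform convergence. Baths with $\dim\mathcal B<\infty$ are dense: it suffices to round the spectrum of $iD$ towards zero by an odd function with finitely many values.

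The \emph{impurity algebra} of $\Delta$ is the graded tensor product of $\mathfrak a$ with the Clifford algebra of $\mathcal B$, in which $\{\phi,\phi'\}=2\langle\phi,\phi'\rangle$ for $\phi,\phi'\in\mathcal B$. Its free dynamics fixes $\mathfrak a$ and acts by $e^{sD}$ on $\mathcal B$. Its dynamics $\alpha$ is the perturbation of the free one by $\mathbf h+\frac i2\gamma^Tb$. We write $A(s)=\alpha_s(A)$, and we call \emph{word} any polynomial in the elements $\theta(s)$ and $b_a(s)$, with $\theta\in\mathfrak a$ and $s\in\R$.

Recall that a positive functional $\psi$ is KMS if
\begin{equation}\label{KMS}
\int\varphi(s)\psi\big(A\alpha_s(B)\big)ds=\int\varphi(s+i\beta)\psi\big(\alpha_s(B)A\big)ds
\end{equation}
for all $A,B$ and all $\varphi$ with Fourier transform in $C_c^\infty(\R)$. Such a functional is invariant under $\alpha$. Relation \eqref{KMS} passes to the limit along bounded sequences $A_n,B_n$, provided that the orbits of the $B_n$ are equicontinuous in norm. We use two classical facts.

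\begin{theorem}[\cite{Ar}; {\cite[Corollary 5.4.5]{BR}}]\label{classical}
\leavevmode
\begin{enumerate}
\item The dynamics induced on a Clifford algebra by a strongly continuous orthogonal group has exactly one even KMS state.
\item Perturbing a $C^*$-dynamical system by a self-adjoint element of the algebra induces a canonical bijection between the KMS states of the two systems.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{impurity}
The impurity algebra has a unique even KMS state $\langle\cdot\rangle_\Delta$. For each word $A$, the map $\Delta\mapsto\langle A\rangle_\Delta$ is continuous. The law $P_\Delta$ of the label satisfies
\begin{equation}\label{labels}
P_\Delta(i)=\varrho\,\zeta_{h^i}(\Delta)P_\Delta(0),\qquad1\le i\le q.
\end{equation}
Here $\zeta_{h'}$ is continuous, does not depend on the decoration, and satisfies $|\log\zeta_{h'}|\le\beta\|h'-h\|$.
\end{lemma}

\begin{proof}
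A KMS state of the free dynamics is the product of the tracial state of the register and a KMS state of a Clifford algebra. The perturbation is even, so the bijection of Theorem \ref{classical} preserves even states. This proves the first claim.

If $\Delta_n\to\Delta$, the elements of $\mathfrak a$ and the sequences $(e^{sD_n}b_a)_n$ satisfy the relations of the impurity algebra of $\Delta$ in any ultraproduct. The Dyson series shows that the dynamics agree. The limit state is even and KMS, so it equals $\langle\cdot\rangle_\Delta$.

For a finite-dimensional bath, \eqref{labels} holds with $\zeta_{h'}$ equal to the ratio of the partition functions of $h'$ and of $h$, each coupled to the bath. The general case follows by continuity.
\end{proof}

We write $\langle\cdot\rangle_{i,\Delta}$ for this state conditioned on the label $i$. For $i=0$, its restriction to the algebra generated by $\gamma$ and $\mathcal B$ does not depend on the decoration.

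\subsection{Subordination function of a site}
The next lemma shows that, at the level of two-point functions, an interacting site behaves as a free site which depends on the bath.

\begin{lemma}\label{subord}
Let $G(s)=\langle\gamma(s)\bullet\gamma\rangle_{i,\Delta}$. Then
$$\langle b(s)\bullet\gamma\rangle_{i,\Delta}=-(\Delta*G)(s),\qquad s\ge0.$$
Moreover, the unique continuous solution $g=g[i,\Delta]$ of
\begin{equation}\label{dyson}
G=g-g*\Delta*G
\end{equation}
is the compression to $\R^m$ of a strongly continuous orthogonal group. It depends continuously on $\Delta$, locally uniformly in $s$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the real Hilbert space obtained from the odd self-adjoint elements with the inner product $\frac12\langle\{A,B\}\rangle_{i,\Delta}$. The dynamics induces an orthogonal group $e^{s\mathcal L}$ on $\mathcal K$. This space contains $\mathcal B$ isometrically, and the $\gamma_a$ are orthonormal and orthogonal to $\mathcal B$. Define a skew-adjoint operator of finite rank by
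$$N\phi=\sum_a\big(\langle\phi,\gamma_a\rangle b_a-\langle\phi,b_a\rangle\gamma_a\big).$$
For $\phi$ in the domain of $D$, the equation of motion reads $\mathcal L\phi=D\phi+N\phi$. Hence the group generated by $\mathcal L_0=\mathcal L-N$ acts as $e^{sD}$ on $\mathcal B$, and it preserves $\mathcal B^\perp$. Setting $g(s)_{ac}=\langle e^{s\mathcal L_0}\gamma_a,\gamma_c\rangle$, we get
$$Ne^{s\mathcal L_0}\gamma_a=\sum_cg(s)_{ac}b_c,\qquad Ne^{s\mathcal L_0}b_a=-\sum_c\Delta(s)_{ac}\gamma_c.$$
Apply Duhamel's formula
$$e^{s\mathcal L}=e^{s\mathcal L_0}+\int_0^se^{s'\mathcal L}Ne^{(s-s')\mathcal L_0}ds'$$
to $b_a$ and to $\gamma_a$, and take the inner product with $\gamma_c$. This gives the two identities.

The function $G$ is uniformly Lipschitz in $s$, and continuous in $\Delta$ by Lemma \ref{impurity}. Since \eqref{dyson} is a Volterra equation for $g$, its solution is unique and continuous in $\Delta$.
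\end{proof}

\subsection{Deconvolution of the labels}
A label is a noisy observation of the bath. The following result, proved in Appendix \ref{AppB}, allows us to invert this noise in the mean.

\begin{proposition}\label{dense}
As $h'$ runs over all probes, the functions $\zeta_{h'}$ span a dense subspace of $C(\D)$.
\end{proposition}

\begin{corollary}\label{deconv}
Let $\epsilon'>0$, and consider finitely many real continuous functions $\Phi$, each defined on some power $\D^l$. There are probes $h^1,\ldots,h^q$ with the following property. For every small enough $\varrho$ and each $\Phi$, there is a function $\Psi$ on $\{0,\ldots,q\}^l$ such that
$$\Big|\sum_{i_1,\ldots,i_l}\Psi(i_1,\ldots,i_l)\prod_{a=1}^lP_{\Delta_a}(i_a)-\Phi(\Delta_1,\ldots,\Delta_l)\Big|\le\epsilon'\quad\text{on }\D^l.$$
\end{corollary}

\begin{proof}
By Proposition \ref{dense}, each $\Phi$ is within $\epsilon'/2$ of a finite sum $\sum c_{i_1\ldots i_l}\prod_a\zeta_{h^{i_a}}(\Delta_a)$, with all $i_a\ge1$. Let $\Psi=\varrho^{-l}c$ if no label is zero, and $\Psi=0$ otherwise. By \eqref{labels}, the mean of $\Psi$ is this finite sum multiplied by $\prod_aP_{\Delta_a}(0)$. The last factor goes to one uniformly as $\varrho\to0$.
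\end{proof}

\section{Subordination on the lattice}\label{S4}

In this section, we fix a decoration and a sequence of systems which satisfy Condition \ref{cond}, with $|t|_\infty\to0$ and $L\to\infty$. The index $n$ of the sequence is usually omitted, and limits in $n$ are taken along a free ultrafilter. Let $u$, $u'$ and $\kappa$ be the limits of the share of $J$, of the share of its complement and of $\kappa_n$. We assume that $u>0$.

Let $\LL$ be the free abelian group with generators $e_1,e_1',e_2,e_2',\ldots$ We relate it to the $n$-th system in two ways.
\begin{itemize}
\item \emph{Sampling.} Send $e_1,e_2,\ldots$ to the unit vectors of axes drawn from $J$ without replacement, with probabilities proportional to $t_j^2$. Do the same for $e'_1,e'_2,\ldots$ in the complement of $J$. For large $n$, this embeds any given finite part of $\LL$ in $\Lambda$. Any fixed number of draws are asymptotically independent in total variation.
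\item \emph{Restriction.} View $\Z^d$ as a subgroup of $\LL$, by assigning distinct generators $e_l$ to the axes in $J$ and distinct generators $e'_l$ to the others.
\end{itemize}

\begin{proposition}\label{lattice}
There is a random field $(\sigma_x,\Delta_x)_{x\in\LL}$ of labels and baths, whose law is invariant under translations and under permutations of each family of generators, with the following properties.
\begin{enumerate}
\item The law of finitely many labels is the limit of the law of the sampled labels under $\omega_n$.
\item For each finite $S\subset\LL$, the law of $(\sigma_x,\Delta_x)_{x\in S}$ has a density between $e^{-2\beta\kappa|S|}$ and $e^{2\beta\kappa|S|}$ with respect to a law under which, given the baths, the labels are independent with laws $P_{\Delta_x}$.
\item Let $\mathbf g$ be the block diagonal operator on $\ell^2(\Z^d;\R^m)$ with blocks $g_x=g[\sigma_x,\Delta_x]$, and let $\mathbf G$ solve
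\begin{equation}\label{free}
\mathbf G=\mathbf g+\mathbf g*K\mathbf G.
\end{equation}
Then $\|\mathbf G(s)\|\le1$ and, for every $s\ge0$,
$$\omega_n\big(b_0^J(s)\bullet\gamma_0\big)-\E\big(K^J\mathbf G(s)\big)_{00}\longrightarrow0.$$
\end{enumerate}
\end{proposition}

We first construct the field and derive an equation for the Green function. The proposition is proved at the end of the section.

\subsection{The field of baths}
Let $\alpha$ and $\alpha^x$ be the dynamics of $\mathbf H$ and $\mathbf H^x$. For sampled sites $x$ and $y$, set
$$Z_x(s)=\alpha^x_s(b_x)\bullet b_x,\qquad O_{xy}(s)=t_{xy}^{-1}\,\alpha_s^x(b_x)\bullet\gamma_y\quad(y\ne x),$$
$$Y_{xy}(s)=t_{xy}^{-1}\,\gamma_x(s)\bullet\gamma_y,\qquad Y'_{xy}(s)=t_{xy}^{-1}\,b_x(s)\bullet\gamma_y.$$
We regard the sample as a classical variable, so observables are operator-valued functions of it and $\omega_n$ includes the average over it. Let $\mathfrak A$ be the ultraproduct of these $C^*$-algebras, namely the bounded sequences modulo those whose norm goes to zero. Let $\omega=\lim\omega_n$.

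Let $\mathcal Z\subset\mathfrak A$ be generated by the entries of all the $\alpha_{s'}(Z_x(s))$, with $x\in\LL$. Let $\mathfrak B_x$ be generated by $\mathcal Z$, the one-site algebra $\mathfrak a_x$ and the $\alpha^x_s(b_x)$. Corollary \ref{commute} gives the following facts in $\mathfrak A$.
\begin{itemize}
\item On a bounded time interval, $O_{xy}$, $Y_{xy}$, $Y'_{xy}$ and their Lipschitz constants are bounded by $C^{1+|x-y|}$.
\item The algebra $\mathcal Z$ is commutative. It commutes with every $\mathfrak B_x$, $Y_{xy}$ and $Y'_{xy}$.
\item The entries of $O_{xy}(s)$ commute with $\mathfrak B_x$.
\end{itemize}
We have $\alpha_s=\operatorname{Ad}(U_s)\circ\alpha^x_s$, where $U_s$ is the Dyson series of $\mathbf h_x+\frac i2\gamma_x^Tb_x$ with respect to $\alpha^x$. By \eqref{C0}, $U_s\in\mathfrak B_x$. Hence $\alpha$ and $\alpha^x$ agree on $\mathcal Z$, and $\alpha$ restricts to a strongly continuous group on $\mathfrak B_x$.

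For a finite $S\subset\LL$, let $W^S$ be obtained from $W$ by setting the labels of the sampled sites of $S$ to zero. Let $\omega^S$ be the limit of the Gibbs states of $\mathbf H+W^S$, averaged over the sample. Then
\begin{equation}\label{density}
\omega=\omega^S(R^S\,\cdot\,),\qquad e^{-2\beta\kappa|S|}\le R^S\le e^{2\beta\kappa|S|},
\end{equation}
where $R^S$ is represented by functions of the labels and of the sample.

\begin{lemma}\label{factor}
Let $x\in S$. For $\omega^S$-almost every character of $\mathcal Z$, the value of $\alpha_{s'}(Z_x(\cdot))$ is a bath $\Delta_x$ which does not depend on $s'$. If $O\in\mathfrak A$ is even and commutes with $\mathfrak B_x$, then for every word $A$ at the site $x$,
\begin{equation}\label{fact}
\omega^S(OA)=\omega^S\big(O\,\langle A\rangle_{\Delta_x}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be an extreme point of the compact convex set of even KMS states of $\mathfrak B_x$. For $0\le z\le1$ in $\mathcal Z$, the functional $\psi(z\,\cdot\,)$ is even, KMS and dominated by $\psi$, so it is proportional to $\psi$. The restriction of $\psi$ to $\mathcal Z$ is therefore a character, which is invariant under $\alpha$.

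Consider any invariant character, and the quotient of $\mathfrak B_x$ by the ideal which its kernel generates. Since
$$\alpha^x_s(b_x)\bullet\alpha^x_{s'}(b_x)=\alpha_{s'}\big(Z_x(s-s')\big),$$
the left-hand side becomes a scalar matrix $\Delta(s-s')$ in this quotient. By \eqref{C0}, $\Delta\in\D$. The quotient is thus an image of the impurity algebra of $\Delta$, with the same dynamics.

Lemma \ref{impurity} now gives $\psi(A)=\langle A\rangle_\Delta$. The right-hand side is continuous on the closed set of invariant characters. By the Krein--Milman theorem, every even KMS state $\psi$ is supported on this set and satisfies $\psi(A)=\psi(\langle A\rangle_{\Delta_x})$.

It remains to check that $\omega^S(O\,\cdot\,)$ is KMS on $\mathfrak B_x$. By linearity, we may assume $O\ge0$. For finite $n$, $W^S$ commutes with $\mathbf H$ and with the generators of $\mathfrak B_x$. Hence $\omega^S$ satisfies \eqref{KMS} for all $A\in\mathfrak A$ and $B\in\mathfrak B_x$. Replace $A$ by $OA$, and commute $O$ with $\alpha_s(B)$.
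\end{proof}

The algebra generated by $\mathcal Z$ and by the labels of the sites of $\LL$ is commutative. We define the field $(\sigma_x,\Delta_x)$ by restricting $\omega$ to it. For $B$ commuting with this algebra, let $\overline B$ be its conditional expectation, defined by $\E[z\overline B]=\omega(zB)$ for all $z$ in the algebra. Then $|\overline B|\le\|B\|$.

For $O$ as in Lemma \ref{factor} and a word $A$ in the $\gamma_x(s)$ and $b_x(s)$, we have
\begin{equation}\label{fact2}
\overline{OA}=\overline O\,\langle A\rangle_{\sigma_x,\Delta_x}.
\end{equation}
Indeed, take $S=\{x\}$ and write $R^Sz=\sum_i\pi_{x,i}z_i$, where $z_i$ commutes with $\mathfrak B_x$. Then apply \eqref{fact}, with $z_iO$ in place of $O$, to the words $\pi_iA$ and $\pi_i$.

\subsection{Equation for the Green function}
Set $\G_{xy}=\overline{Y_{xy}}$ and $\G'_{xy}=\overline{Y'_{xy}}$.

\begin{lemma}\label{equation}
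For all $x,y\in\LL$,
\begin{align}
\G_{xy}&=\delta_{xy}g_x+g_x*\G'_{xy},\label{eq1}\\
\G'_{xy}&=k\sum_z\G_{zy}+k\lim_{l\to\infty}\sum_\pm\big(u\,\G_{x\pm e_l,y}+u'\,\G_{x\pm e'_l,y}\big).\label{eq2}
\end{align}
In \eqref{eq2}, $z$ runs over the neighbours of $x$ which are closer to $y$, and the limit is weak in $L^2$.
\end{lemma}

\begin{proof}
Let $G$ be the function of Lemma \ref{subord} for $(\sigma_x,\Delta_x)$. For $y=x$, \eqref{fact2} gives $\G_{xx}=G$ and $\G'_{xx}=-\Delta_x*G$, so \eqref{eq1} is \eqref{dyson}.

Let $y\ne x$. An odd operator $B$ supported away from $x$ satisfies
$$i[\mathbf H-\mathbf H^x,B]=-\frac12\sum_a\gamma_{x,a}\{b_{x,a},B\}.$$
Differentiating $\alpha_s\alpha^x_{-s}(\gamma_y)$ therefore yields, for finite $n$,
$$\gamma_{y,c}=\alpha_s\alpha^x_{-s}(\gamma_{y,c})+t_{xy}\int_0^s\sum_a\gamma_{x,a}(s')\,\alpha_{s'}\alpha^x_{-s'}\big(O_{xy}(s')_{ac}\big)ds'.$$
Take the anticommutator with $\gamma_x(s)$ or with $b_x(s)$, and divide by $2t_{xy}$. The first term on the right contributes $0$ in the first case, and $\alpha_s\alpha^x_{-s}(O_{xy}(s))$ in the second. In $\mathfrak A$, the entries of $O_{xy}$ commute with $\mathfrak B_x$, so they are fixed by $\alpha_s\alpha^x_{-s}=\operatorname{Ad}(U_s)$. Thus,
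\begin{align*}
Y_{xy}(s)&=\int_0^s\big(\gamma_x(s)\bullet\gamma_x(s')\big)O_{xy}(s')\,ds',\\
Y'_{xy}(s)&=O_{xy}(s)+\int_0^s\big(b_x(s)\bullet\gamma_x(s')\big)O_{xy}(s')\,ds'.
\end{align*}
By \eqref{fact2} and Lemma \ref{subord},
$$\G_{xy}=G*\overline{O_{xy}},\qquad\G'_{xy}=\overline{O_{xy}}-\Delta_x*G*\overline{O_{xy}}.$$
Together with \eqref{dyson}, this gives \eqref{eq1}.

For finite $n$, the definition of $b_x$ gives
$$Y'_{xy}=k\sum_{|z-x|=1}\frac{t_{xz}t_{zy}}{t_{xy}}\,Y_{zy},$$
where axes of zero weight are omitted. The coefficient is $1$ if $z$ is closer to $y$. Otherwise it is $t_j^2$, where $j$ is the axis of the step. Test this identity against an observable which involves finitely many generators of $\LL$. The axes of these generators contribute $O(|t|_\infty^2)$ to the terms of the second kind. Up to a vanishing error, the sum over the other axes of $J$ is $u$ times the average over the axis of an unused generator $e_l$. The same holds for the complement of $J$. This proves \eqref{eq2}.
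\end{proof}

\begin{proof}[Proof of Proposition \ref{lattice}]
The states $\omega_n$ are translation invariant, and the sampled axes are asymptotically exchangeable. Hence the law of the field has the stated invariances, and the family $(\G_{xy})$ is covariant under them. Property (1) holds by construction. For (2), apply \eqref{fact} successively at the sites of $S$, with $A$ a label projection and $O$ a function of the baths and of the other labels. This gives the conditional independence under $\omega^S$, and \eqref{density} gives the bound on the density.

We turn to (3). By Lemma \ref{subord}, $\mathbf g$ is the compression of an orthogonal group. Adding the bounded skew-adjoint operator $K$ to its generator gives another orthogonal group, whose compression solves \eqref{free}. Therefore $\|\mathbf G(s)\|\le1$.

For $x\in\Z^d$, set
$$\widehat G_x=t_{x0}\G_{x0},\qquad E_x=(K\widehat G)_x-t_{x0}\G'_{x0}.$$
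As $e_l$ runs over the generators which do not occur in $x$, the variables $\G_{x+e_l,0}(s)$ are exchangeable. Their differences from their weak limit are thus pairwise orthogonal. The same holds for $x-e_l$ and $x\pm e'_l$. Since $\sum_jt_j^4\le|t|_\infty^2$, \eqref{eq2} yields, on a bounded time interval,
$$\big(\E|E_x(s)|^2\big)^{1/2}\le\varepsilon_n\,C^{1+|x|}t_{x0},\qquad\varepsilon_n=|t|_\infty+|u_n-u|+|u'_n-u'|\longrightarrow0.$$
For large $n$, the sum
$$\sum_xC^{2|x|}t_{x0}^2=\prod_j\frac{1+C^2t_j^2}{1-C^2t_j^2}$$
is bounded. Hence $\widehat G(s)\in\ell^2$, and $\E\|E(s)\|_{\ell^2}^2\to0$ locally uniformly in $s$.

By \eqref{eq1}, $\widehat G=\mathbf g_{\cdot0}+\mathbf g*K\widehat G-\mathbf g*E$. Comparing with \eqref{free}, we get
$$\widehat G-\mathbf G_{\cdot0}=-\mathbf G*E,$$
so that $\E\|\widehat G(s)-\mathbf G(s)_{\cdot0}\|^2_{\ell^2}\to0$. The rows of $K^J$ are bounded in $\ell^2$. Therefore,
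$$\lim\E\big(K^J\mathbf G(s)\big)_{00}=\lim\E\big(K^J\widehat G(s)\big)_0=uk\sum_\pm\E\,\G_{\pm e_1,0}(s).$$
By the definition of the sampling, the last expression is $\lim\omega_n(b_0^J(s)\bullet\gamma_0)$.
\end{proof}

\section{Comparison results for the free energy}\label{S5}

\subsection{Energy of a small family of axes}
Set $\rho(s)=\big(2\beta\sinh(\pi s/\beta)\big)^{-1}$, so that $s\rho(s)\le1$ for $s>0$.

\begin{lemma}\label{gaudin}
Under Condition \ref{cond}, let $\chi(s)=\tr\omega(b_0^J(s)\bullet\gamma_0)$. Then $|\chi(s)|\le C\min(1,|s|)$, uniformly in $t$, $L$ and $W$, and
$$\frac{\omega(V^J)}{|\Lambda|}=\int_0^\infty\rho(s)\chi(s)\,ds.$$
\end{lemma}

\begin{proof}
The Hamiltonians $\mathbf H$ and $\mathbf H+W$ give the same evolution to the Majorana operators. The bound follows from the invariance of $\omega$, since $\chi(0)=0$ and $\|[\mathbf H,\gamma_{0,a}]\|\le C$. Expand in an eigenbasis of $\mathbf H+W$, and use
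$$\text{p.v.}\int_\R\frac{e^{isE}}{\beta\sinh(\pi s/\beta)}\,ds=i\tanh\frac{\beta E}2.$$
This gives $\omega(i\gamma_0^Tb_0^J)=2\int_\R\rho\chi$. By translation invariance, $\chi(s)$ is the trace per site of $K^J$ times the matrix $\omega(\gamma(s)\bullet\gamma)$. This matrix is transposed when $s$ changes sign, and $K^J$ is antisymmetric. Hence $\chi$ is odd, and the formula follows.
\end{proof}

The subordination relation gives a bound which is linear in the share and valid at all times. We write $\|k\|_2$ for the Hilbert--Schmidt norm of $k$.

\begin{lemma}\label{tail}
In the setting of Proposition \ref{lattice},
$$\big|\E\tr\big(K^J\mathbf G(s)\big)_{00}\big|\le2\|k\|_2^2\,u_ns.$$
\end{lemma}

\begin{proof}
Let $\mathbf G^0$ solve \eqref{free} with $K-K^J$ in place of $K$. Then $\|\mathbf G^0(s)\|\le1$ and
$$\mathbf G=\mathbf G^0+\mathbf G^0*K^J\mathbf G.$$
Since $\mathbf G^0$ does not change the coordinates in $J$, we have $(K^J\mathbf G^0)_{00}=0$. The field is stationary, so $\mathcal T(A)=\E\tr A_{00}$ is a trace on bounded covariant random operators. By the Cauchy--Schwarz inequality,
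$$\big|\mathcal T\big(K^J\mathbf G^0(s-s')K^J\mathbf G(s')\big)\big|\le\mathcal T\big((K^J)^TK^J\big)=2\|k\|_2^2u_n.$$
Integrating over $s'\in[0,s]$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kubo}]
We first choose the parameters. Take $T$ such that
$$2\|k\|_2^2\int_T^\infty s\rho(s)\,ds\le\epsilon/3.$$
For a closed walk $w=(x_0,\ldots,x_\ell)$ and a field of labels and baths, set
$$\Phi_w=\int_0^T\rho(s)\tr\big((kg_{x_1})*\cdots*(kg_{x_\ell})\big)(s)\,ds.$$
Since $\|g_x(s)\|\le1$, we have, for every decoration,
$$|\Phi_w|\le\phi_\ell:=\frac{m\|k\|^\ell T^{\ell-1}}{(\ell-1)!}.$$
For even $\ell\ge2$, let $A_\ell=2^\ell(\ell-1)!!$. The series $\sum A_\ell\phi_\ell$ converges, so we can choose $r$ with $\sum_{\ell>r}A_\ell\phi_\ell\le\epsilon/3$. Set $\epsilon'=\epsilon/(6\sum_{\ell\le r}A_\ell)$.

When all the labels along $w$ vanish, $\Phi_w$ is a continuous function of the baths at the distinct sites of $w$. This function depends only on the shape of $w$, and not on the decoration. Apply Corollary \ref{deconv} to these finitely many functions, for $\ell\le r$. This gives the probes, and also the functions $\Psi$ once $\varrho$ is fixed. We take $\varrho$ so small that, in addition, the right-hand side of \eqref{decor} is at most $\epsilon$ and
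$$2r\max_{\ell\le r}\phi_\ell\cdot\max_{\Delta\in\D}\big(1-P_\Delta(0)\big)\le\epsilon'.$$
For conditionally independent labels with laws $P_{\Delta_x}$, the means of $\Phi_w$ and $\Psi_w$ then differ by at most $2\epsilon'$.

It suffices to prove the bound in the limit along an arbitrary sequence with $|t|_\infty+1/L\to0$. If $u_n\to0$, it follows from $\|V^J\|\le C\sqrt{u_n}\,|\Lambda|$ and $\|X^J\|\le C_\epsilon u_n|\Lambda|$. Otherwise, we are in the setting of Section \ref{S4}.

Iterating \eqref{free} gives
$$\int_0^T\rho(s)\tr\big(K^J\mathbf G(s)\big)_{00}\,ds=\sum_wt_w\Phi_w,$$
where $w$ runs over the closed walks from $0$ in $\Z^d$ whose first step is in $J$. By Lemma \ref{walks}, the walks with at least four steps in $J$ contribute at most $u_n^2\sum A_\ell\phi_\ell$. Those with two steps in $J$ and length larger than $r$ contribute at most $\epsilon u_n/3$. Let $\mathcal W$ be the set of the remaining walks. By Lemma \ref{gaudin}, Proposition \ref{lattice}(3) and Lemma \ref{tail},
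\begin{equation}\label{step1}
\lim\Big|\frac{\omega_n(V^J)}{|\Lambda|}-\sum_{w\in\mathcal W}t_w\E\Phi_w\Big|\le\frac{2\epsilon u}3+C_\epsilon u^2.
\end{equation}
Here the limit commutes with the integral in $s$, since the integrands are dominated and locally equicontinuous on $(0,\infty)$.

By Proposition \ref{lattice}(2), $|\E\Phi_w-\E\Psi_w|\le2\epsilon'+C_\epsilon\kappa$ for $w\in\mathcal W$. Hence,
\begin{equation}\label{step2}
\lim\sum_{w\in\mathcal W}t_w|\E\Phi_w-\E\Psi_w|\le\frac{\epsilon u}3+C_\epsilon\kappa u.
\end{equation}
Finally, for $L>r$, translation invariance and \eqref{X} give
$$\frac{\omega_n(X^J)}{|\Lambda|}=\sum_{w\in\mathcal W}t_w\,\omega_n(\Psi_w).$$
By Lemma \ref{walks}, the walks which use some axis more than twice have vanishing total weight. The others are obtained from finitely many walks in $\LL$ by assigning distinct axes to the generators. For each of these walks in $\LL$, the weight $t_w$ is the product of the $t_j^2$ over the assigned axes. After normalization, this is asymptotically the law of the sampling. Proposition \ref{lattice}(1) and the permutation invariance of the field thus give
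$$\sum_{w\in\mathcal W}t_w\big(\omega_n(\Psi_w)-\E\Psi_w\big)\longrightarrow0.$$
Together with \eqref{step1} and \eqref{step2}, this proves the theorem.
\end{proof}

\subsection{Spreading the hopping}
Fix $\epsilon$ and the objects given by Theorem \ref{kubo}. By Lemma \ref{walks} and translation invariance, changing one label changes $X^J$ by at most $C_\epsilon u$. Below, $C_\epsilon$ may be enlarged from line to line.

Recall that a vector $a$ majorizes $a'$ if $a'$ is a convex combination of permutations of $a$. For nonnegative vectors with the same sum, this holds whenever no entry of $a'$ exceeds the smallest nonzero entry of $a$.

\begin{proposition}\label{compare}
Let $t$ and $t'$ be unit weights which agree outside $J$. Suppose that $(t_j^2)_{j\in J}$ majorizes $(t_j'^2)_{j\in J}$, and that their common sum $u$ is at most $\min(1/2,1/C_\epsilon)$. Then
$$\mathbf f(t)\le\mathbf f(t')+2u(\epsilon+C_\epsilon u)+o(1),$$
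where $o(1)$ goes to zero with $|t|_\infty$, uniformly in $t$, $t'$ and $J$.
\end{proposition}

\begin{proof}
Let $\mathbf H_0=\mathbf H-V^J$, which is the same for $t$ and $t'$. For $0\le\lambda\le1$, set
$$\varphi(\lambda)=F\Big(\mathbf H_0+\lambda V^J+\frac{1-\lambda^2}2X^J\Big).$$
The corresponding Gibbs state $\omega_\lambda$ satisfies Condition \ref{cond}, with the weights in $J$ multiplied by $\lambda$ and with $\kappa\le C_\epsilon u$. Moreover,
$$\varphi'(\lambda)=\frac1{\lambda|\Lambda|}\,\omega_\lambda\big(\lambda V^J-\lambda^2X^J\big).$$
The $X_j$ do not depend on the weights in $J$, so Theorem \ref{kubo} gives
$$|\varphi'(\lambda)|\le u(\epsilon+C_\epsilon u)+o(1)/\lambda.$$
We also have $|\varphi'|\le C_\epsilon$. Integrating over $\lambda$ yields
\begin{equation}\label{integrate}
\Big|F(\mathbf H)-F\Big(\mathbf H_0+\frac12\sum_{j\in J}t_j^2X_j\Big)\Big|\le u(\epsilon+C_\epsilon u)+o(1).
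\end{equation}
The same bound holds for $t'$, because $|t'|_\infty\le|t|_\infty$.

The function $a\mapsto F(\mathbf H_0+\frac12\sum_{j\in J}a_jX_j)$ is concave. It is also symmetric, since a permutation of the axes in $J$ fixes $\mathbf H_0$ and permutes the $X_j$. Its value at $(t_j'^2)$ is therefore at least its value at $(t_j^2)$. We conclude by using \eqref{integrate} and letting $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f_+$ and $f_-$ be the upper and lower limits of $f(t)$ as $|t|_\infty\to0$ with $|t|=1$. Fix $\epsilon>0$, and then $0<\delta\le\min(1/2,1/C_\epsilon,\epsilon/C_\epsilon)$.

Let $t$ be a unit weight with positive entries and $|t|_\infty^2\le\delta/2$. Split its axes into $B\le1+2/\delta$ blocks, with shares $u_1,\ldots,u_B\in(0,\delta]$. Take unit weights $t'$ with $|t'|_\infty\to0$ and $f(t')\to f_-$. Their axes can be split into $B$ blocks whose shares converge to $u_1,\ldots,u_B$. Rescale each block so that these shares are exactly $u_1,\ldots,u_B$. By \eqref{Lip}, we still have $f(t')\to f_-$.

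Eventually, every entry of $t'$ is smaller than every entry of $t$. After adding zeros to the blocks of $t$, the squared entries of each of them majorize those of the corresponding block of $t'$. Replace the blocks of $t$ by those of $t'$, one at a time. All the intermediate weights have norm one and largest entry at most $|t|_\infty$. By Proposition \ref{compare},
$$\mathbf f(t)\le\mathbf f(t')+\sum_{i=1}^B2u_i(\epsilon+C_\epsilon\delta)+B\,o(1)\le\mathbf f(t')+4\epsilon+(1+2/\delta)\,o(1),$$
where $o(1)$ goes to zero with $|t|_\infty$ and does not depend on $t'$.

We now use \eqref{decor}, take the limit in $t'$, and then let $|t|_\infty\to0$. This gives $f_+\le f_-+5\epsilon$. Since $\epsilon$ is arbitrary, $f_+=f_-$.
\end{proof}

\appendix

\section{Walks and commutators in high dimension}\label{AppA}

\subsection{Counting walks}
\begin{lemma}\label{kernel}
For $c>0$, we have $(e^{cp})_{xy}\le e^{2c^2}(2c)^{|x-y|}t_{xy}$.
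\end{lemma}

\begin{proof}
The kernel is a product over the axes. On an even cycle, a walk between two points at distance $a$ has length $a+2l$ for some $l\ge0$. The factor of the axis $j$ is therefore at most
$$\sum_{l\ge0}\frac{(2ct_j)^{a+2l}}{(a+2l)!}\le(2ct_j)^a\cosh(2ct_j)\le(2ct_j)^ae^{2c^2t_j^2}.\qedhere$$
\end{proof}

\begin{lemma}\label{walks}
Let $J$ have share $u$. Consider the closed walks from $0$ of even length $\ell$, in $\Z^d$ or in $\Lambda$ with $L>\ell$, and let $A_\ell=2^\ell(\ell-1)!!$. The sum of the weights $t_w$ is at most
\begin{itemize}
\item $A_\ell u$ over the walks with exactly two steps in $J$,
\item $A_\ell u^2$ over the walks with at least four steps in $J$,
\item $\ell^2A_\ell|t|_\infty^2$ over the walks which use some axis more than twice.
\end{itemize}
Moreover, the sum of the $t'_w$ over the walks from $0$ of length $\ell$ which occur in $X_j$ is at most $A_\ell$.
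\end{lemma}

\begin{proof}
The steps of such a walk can be matched into pairs of opposite steps, and there are $(\ell-1)!!$ matchings. Summing over the axis and the orientation of one pair gives $2u$ inside $J$, and at most $2$ outside $J$. There are at most $2^{\ell/2}$ choices for the set of pairs which lie in $J$. This proves the first two bounds and the last one. For the third, two pairs share an axis, and $\sum_jt_j^4\le|t|_\infty^2$.
\end{proof}

\subsection{Commutator bounds}
Fix a decoration and a bounded time interval. In this subsection, $C$ may depend on them, but not on $t$ or $L$. The letter $M$ denotes a kernel of the form $Ce^{Cp}$, which may change from line to line. With this convention, $pM\le M$ and $M^2\le M$ entrywise. By Lemma \ref{kernel}, for $|t|_\infty$ small enough,
\begin{equation}\label{flat}
M_{xy}\le C^{1+|x-y|}t_{xy},\qquad\max_{x\ne y}M_{xy}\le C|t|_\infty.
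\end{equation}
Let $\theta,\theta'$ run over a homogeneous basis of $\mathfrak a$. For a homogeneous operator $B$, set
$$\partial_y(B)=\max_\theta\|[\theta_y,B\}\|.$$

\begin{lemma}\label{LRB}
For the dynamics of $\mathbf H$ or of $\mathbf H^x$,
\begin{align}
\|[\theta_z(s),B\}\|&\le(M\partial(B))_z,\label{LR1}\\
\big\|\big[[\theta_z(s),\theta'_y\},B\big\}\big\|&\le\sum_vM_{zv}M_{vy}(M\partial(B))_v.\label{LR2}
\end{align}
For the dynamics of $\mathbf H^x$ and $z\ne x$, the sum in \eqref{LR2} can be restricted to $v\ne x$.
\end{lemma}

\begin{proof}
The derivative of $\theta_z(s)$ is a linear combination, with bounded coefficients, of terms $\theta''_z(s)$ and $\theta''_z(s)b_{z,a}(s)$. In the cavity case, the site $x$ is omitted from $b_z$. Each factor has norm at most $C$ at all times.

Let $\mathsf a_z(s)$ be the maximum over $\theta$ of the left-hand side of \eqref{LR1}. Apply the Leibniz rule, and expand $b_z$ only when it lies inside a commutator. For $s\ge0$, we get
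$$\mathsf a(s)\le\partial(B)+C\int_0^s(1+p)\,\mathsf a(s')\,ds'.$$
Iterating gives \eqref{LR1}.

Let $\mathsf b_z(s)$ be the corresponding maximum for \eqref{LR2}. Then $\mathsf b_z(0)\le C\delta_{zy}\partial_y(B)$. When the Leibniz rule is applied twice, the two commutators fall either on the same factor or on different factors. In the second case, \eqref{LR1} bounds the term by $\mathsf c_z=M_{zy}(M\partial(B))_z$. Hence,
$$\mathsf b(s)\le\mathsf b(0)+C\int_0^s\big((1+p)\,\mathsf b(s')+\mathsf c\big)\,ds'.$$
Iterating gives \eqref{LR2}. In the cavity case, this system involves only sites different from $x$. Negative times are treated in the same way.
\end{proof}

We say that $B$ is \emph{localized at} $z$ if $\partial_v(B)\le M_{vz}$ for all $v$. Since $\|[\theta_v,B(s)\}\|=\|[\theta_v(-s),B\}\|$, \eqref{LR1} gives
\begin{equation}\label{evolve}
\partial(B(s))\le M\partial(B).
\end{equation}
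Thus $\theta_z$, $b_z$, their evolutions under either dynamics, and products of these are localized at $z$.

\begin{corollary}\label{commute}
The operators $O_{xy}$, $Y_{xy}$, $Y'_{xy}$ and their time derivatives are bounded by $C^{1+|x-y|}$. Moreover, for bounded $|x-y|$, the following commutators have norm $O(|t|_\infty)$:
\begin{enumerate}
\item that of $\alpha_{s'}(Z_x(s))$ with an operator localized at any site,
\item that of $O_{xy}(s)$ with an operator localized at $x$,
\item that of $\alpha_{s'}(Z_z(s''))$ with $O_{xy}(s)$, $Y_{xy}(s)$ or $Y'_{xy}(s)$, for any $z$.
\end{enumerate}
\end{corollary}

\begin{proof}
The bounds follow from \eqref{LR1}, the equation of motion used in its proof, and \eqref{flat}. Summing \eqref{LR2} over the neighbours of $x$ gives
\begin{align*}
\|[Z_x(s),B]\|&\le\sum_{v\ne x}(M_{xv})^2(M\partial(B))_v\le|t|_\infty(M\partial(B))_x,\\
\|[O_{xy}(s),B]\|&\le\frac1{t_{xy}}\sum_{v\ne x}M_{xv}M_{vy}(M\partial(B))_v\le C^{1+|x-y|}\max_{v\ne x}(M\partial(B))_v.
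\end{align*}
The first line and \eqref{evolve} prove (1). The second line and \eqref{flat} prove (2). Taking $B=\theta_v$ in the first line and using \eqref{evolve} shows that
$$\partial_v\big(\alpha_{s'}(Z_z(s''))\big)\le|t|_\infty M_{vz}.$$
The second line also holds for $Y_{xy}$ and $Y'_{xy}$ if $v=x$ is included. This proves (3).
\end{proof}

\section{Partition functions of the probes}\label{AppB}

\begin{proof}[Proof of Proposition \ref{dense}]
Let $\nu_l=(2l+1)\pi/\beta$ for $l\ge0$. Let $\mathcal E$ be the Banach space of sequences $S=(S_l)$ of real $m\times m$ matrices with $\sum_l\|S_l\|/\nu_l<\infty$. The function
$$\Xi(S)=\prod_{l\ge0}\det(1+S_l/\nu_l)$$
is entire on the complexification of $\mathcal E$. For a bath $\Delta$, let $\widehat\Delta(z)=\int_0^\infty e^{-zs}\Delta(s)\,ds$. Then $\|\widehat\Delta(z)\|\le C/\Re z$, and $\Delta\mapsto(\widehat\Delta(\nu_l))_l$ is continuous from $\D$ to $\mathcal E$. The symmetric part of $\widehat\Delta(\nu_l)$ is nonnegative, so $\Xi(\widehat\Delta)>0$.

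For a real antisymmetric matrix $A$, the product formula for the hyperbolic cosine gives
$$\tau\big(e^{-\beta\frac i4\xi^TA\xi}\big)=\prod_{l\ge0}\det(1-A/\nu_l).$$
Apply this to a probe $h'$ coupled to a finite-dimensional bath, and take the Schur complement onto the modes $\gamma$. With $\Sigma_l=v(\nu_l-Q)^{-1}v^T$, we obtain
\begin{equation}\label{zeta}
\zeta_{h'}(\Delta)=c(h')\,\frac{\zeta_0(\Delta)}{\Xi(\widehat\Delta)}\,\Xi(\Sigma+\widehat\Delta).
\end{equation}
Here $c(h')>0$ does not depend on $\Delta$, and $\zeta_0$ corresponds to the probe $h'=0$. By continuity, \eqref{zeta} holds on $\D$. The middle factor is positive and continuous. By the Hahn--Banach theorem, it is therefore enough to prove that a signed measure $\pi$ on $\D$ is zero if
$$I(S):=\int\Xi(S+\widehat\Delta)\,d\pi(\Delta)$$
vanishes at the sequence $\Sigma$ of every probe.

These sequences form a convex set which contains $0$, as one sees by taking direct sums of probes. By analyticity, $I$ vanishes on their closed linear span. For $Q=\left(\begin{smallmatrix}0&a\\-a&0\end{smallmatrix}\right)$ and $v=(v_1,v_2)$, we have
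$$\Sigma_l=\frac{\nu_l(v_1v_1^T+v_2v_2^T)+a(v_1v_2^T-v_2v_1^T)}{\nu_l^2+a^2}.$$
For each $a>0$, the span thus contains $\nu_l/(\nu_l^2+a^2)$ times any symmetric matrix, and $1/(\nu_l^2+a^2)$ times any antisymmetric matrix. Let $(c_l)$ be a bounded real sequence such that either
$$\sum_l\frac{c_l}{\nu_l^2+a^2}\qquad\text{or}\qquad\sum_l\frac{c_l}{\nu_l(\nu_l^2+a^2)}$$
vanishes for all $a>0$. Taking residues at $a=i\nu_l$ gives $c=0$. By duality, the span is dense in $\mathcal E$, so that $I=0$ everywhere.

Let $\mathcal F\subset\{0,\ldots,N\}$. Take $S_l$ arbitrary for $l\in\mathcal F$, equal to $R$ times the identity for the other $l\le N$, and zero for $l>N$. The leading coefficient in $R$ of $I(S)$ vanishes. Moreover, $\prod_{l>N}\det(1+\widehat\Delta(\nu_l)/\nu_l)\to1$ uniformly on $\D$ as $N\to\infty$. Hence,
$$\int\prod_{l\in\mathcal F}\det\big(\nu_l+S_l+\widehat\Delta(\nu_l)\big)\,d\pi(\Delta)=0.$$
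The case of an empty $\mathcal F$ gives $\pi(\D)=0$. Each entry of a matrix $A$ is, up to a sign, a coefficient of the polynomial $S\mapsto\det(S+A)$. It follows that the functions
$$(z_1,\ldots,z_j)\longmapsto\int\prod_{i=1}^j\widehat\Delta(z_i)_{a_ic_i}\,d\pi(\Delta)$$
vanish whenever the $z_i$ are distinct frequencies $\nu_l$.

These functions are bounded and holomorphic for $\Re z_i>1$. Since $\sum_l1/\nu_l=\infty$, the Blaschke condition shows that a bounded holomorphic function on this half-plane is zero if it vanishes at all but finitely many $\nu_l$. Applying this to one variable at a time, we see that the functions above vanish identically.

Thus $\pi$ annihilates the unital algebra generated by the entries of the $\widehat\Delta(z)$, for real $z>1$. This algebra separates the points of $\D$, so $\pi=0$ by the Stone--Weierstrass theorem.
\end{proof}

\section{List of parameters}\label{AppC}
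The parameters are chosen in the following order, each depending only on the previous ones.
\begin{itemize}
\item The model $m$, $k$, $h$ and the inverse temperature $\beta$. They determine $C_0$ and $\D$.
\item The accuracy $\epsilon$, the time $T$ and the length $r$.
\item The probes $h^1,\ldots,h^q$, and then their weight $\varrho$. They determine $\Psi$ and $C_\epsilon$.
\item The maximal share $\delta$ of a block.
\item The bound on $|t|_\infty$, then the weight $t$, then $t'$, and finally the side $L$.
\end{itemize}

\end{document}
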